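# Modular forms in the Gromov–Witten theory of K3 fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gromov–Witten invariants of a fibration by complete intersection K3 surfaces are modular in every genus and every base class. The base is any smooth projective variety. After multiplication by the exponential of an explicit Eichler integral, each generating series becomes a polynomial in the second derivative of that integral, with coefficients that are meromorphic quasi-modular forms for a Fricke group. A sum over Feynman graphs turns it into a meromorphic modular form of weight $4g-4$, as heterotic/type II duality predicts. Both facts follow from a finite generation theorem for Calabi–Yau complete intersection fibres of any dimension.

## 1. Introduction

Curves on a fibred variety can be sorted by their image in the base. When the fibres are Calabi–Yau, the generating series for a fixed base class is expected to be a modular form of the kind attached to the fibre. Haghighat, Movasati and Yau [HMY] proved a statement of this type for elliptic fibrations over projective space. Their theorem concerns solutions of a Picard–Fuchs system, that is, the genus zero B-model. They leave the A-model as an open problem, and they tabulate Picard–Fuchs systems of K3 fibrations for later study. In this paper we treat K3 fibrations, on the A-side and in all genera. We first state the results and then describe their origin in string theory.

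### 1.1 Main statement

Let $B$ be a smooth projective variety and $V$ a vector bundle of rank $N$ on it. Let $P$ be the bundle of lines in $V$, and put $H=c_1(\mathcal O_P(1))$. Fix line bundles $L_1,\dots,L_r$ on $B$, and integers $d_i\ge2$ with $\sum d_i=N\geq r+2$. We write $L_i$ also for $c_1(L_i)$. Let $f_i$ be a section of $\mathcal O(d_i)\otimes L_i$, and assume that
$$Y=\{f_1=\dots=f_{r-1}=0\},\qquad X=Y\cap\{f_r=0\}$$
are smooth of the expected dimension. We call $X\to B$ a *complete intersection fibration*. No condition is put on the singular fibres, and $X$ itself need not be Calabi–Yau.

Put $a=\prod d_i^{d_i}$, $\omega_m=\prod(d_im)!/m!^N$, $\omega=\sum\omega_mx^m$ and $\chi_k=1+\frac12+\dots+\frac1k$. Define
$$t=\log x+\frac1\omega\sum_m\omega_m\Big(\sum_id_i\chi_{d_im}-N\chi_m\Big)x^m,\qquad
h=\frac1\omega\sum_m\omega_m\Big(\sum_iL_i\chi_{d_im}-c_1(V)\chi_m\Big)x^m .$$
The series $h$ takes values in $H^2(B)$. We write $q=e^t=e^{2\pi iT}$ and $\theta=x\,d/dx$, and a prime on $h$ denotes $d/dt$. For $\beta\in H_2(B,\mathbb Z)$ put
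$$F_{g,\beta}(\gamma_1,\dots,\gamma_n)=\sum_m\langle\gamma_1,\dots,\gamma_n\rangle^X_{g,\beta,m}\,q^m,$$
where the Gromov–Witten invariant counts curves of $H$-degree $m$ over $\beta$. We always assume $\beta\ne0$ or $2g-2+n>0$.

The K3 fibres are listed in Table 1. Its first row is not a complete intersection in $P$. It refers to the double covers $y^2=f$ of a $\mathbb P^2$-bundle with $f\in H^0(\mathcal O(6))$, which are treated in Appendix A.

| $\nu$ | Fibre of degree $2\nu$ | $a$ | Group | Hauptmodul $x$ |
|---|---|---|---|---|
| 1 | sextic double plane | 1728 | $\mathrm{SL}(2,\mathbb Z)$ | $1/j$ |
| 2 | $(4)\subset\mathbb P^3$ | 256 | $\Gamma_0(2)^+$ | $s/(1+64s)^2$ |
| 3 | $(2,3)\subset\mathbb P^4$ | 108 | $\Gamma_0(3)^+$ | $s/(1+27s)^2$ |
| 4 | $(2,2,2)\subset\mathbb P^5$ | 64 | $\Gamma_0(4)^+$ | $s/(1+16s)^2$ |

*Table 1. Here $s=(\eta(\nu T)/\eta(T))^{24/(\nu-1)}$, and $+$ denotes the extension by the Fricke involution.*

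Let $\mathsf Q_k$ be the space of meromorphic quasi-modular forms of weight $k$ for the group in Table 1, with poles only at elliptic points and cusps.

**Theorem 1.** *Let $X\to B$ be a K3 fibration from Table 1, and let $\gamma_1,\dots,\gamma_n\in H^*(B)$. The components of $h'''$ lie in $\mathsf Q_6$. For every $g$ and $\beta$,*
$$e^{h\cdot\beta}\,F_{g,\beta}(\gamma_1,\dots,\gamma_n)$$
*is a polynomial in the components of $h''$, and its coefficients of degree $k$ lie in $\mathsf Q_{4g-4-4k}$. The same holds for arbitrary $\gamma_i\in H^*(X)$ once they are replaced by the classes $\bar\gamma_i$ defined below.*

We now allow fibres of any dimension. Put $c(y)=\sum c_j(V)y^{N-j}$, $e_i(y)=d_iy+L_i$ and $e=\prod e_i$. Define
$$I=\sum_{m\ge0}I_mx^m,\qquad I_m=\frac{\prod_i\prod_{j=1}^{d_im}(e_i(H)+jz)}{\prod_{j=1}^mc(H+jz)} .$$
For $\alpha\in H^*(X)$, write the push-forward $\iota_*\alpha\in H^*(P)$ as a polynomial of degree $<N$ in $H$ over $H^*(B)$. We define an operator on the whole of $H^*(X)$ by
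$$\mathbb I\,\alpha=\alpha+\sum_{m\ge1}x^m\,(\iota_*\alpha)(H+mz)\,\frac{I_m}{e(H+mz)}.\tag{1}$$
It factors uniquely as $\mathbb I=(1+O(1/z))\,\mathsf R(z)$, with $\mathsf R$ polynomial in $z$. Put
$$\mathsf R_0=\mathsf R(0),\qquad\bar\gamma=\omega^{-1}\mathsf R_0\gamma,\qquad \mathsf O=\mathbb C[x^{\pm1},(1-ax)^{-1}].$$
We have $\bar\gamma=\gamma$ for $\gamma\in H^*(B)$, and $\bar H=(\theta t)H+\theta h$. Let $\mathsf M$ be the $\mathsf O$-algebra generated by the finitely many coefficients of $\mathsf R_0^{-1}\mathsf R$. This is our ring of Calabi–Yau modular forms.

**Theorem 2.** *For every complete intersection fibration, all $g$ and $\beta$, and all $\gamma_i\in H^*(X)$,*
$$e^{h\cdot\beta}F_{g,\beta}(\bar\gamma_1,\dots,\bar\gamma_n)\in\omega^{2g-2}\,\mathsf M .$$

The generators of $\mathsf M$ over $\mathsf O$ can be removed. In the notation of §2.1, put
$$\mathsf G=\mathsf R^\dagger\mathsf R,\qquad \mathbb J=\mathbb I\,\big(\mathsf G(0)^{-1}\mathsf G\big)^{-1/2}\,\mathsf R_0^{-1}.$$
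The operator $\mathbb J$ is symplectic. Its quantization acts on the descendant potential $\mathcal D_X$ by a change of variables and a sum over Feynman graphs.

**Theorem 3.** *In genus $g$ and base class $\beta$, every correlator of $\widehat{\mathbb J}^{-1}\mathcal D_X$ with $n\ge1$ inputs $\bar\gamma_iz^{k_i}$ lies in $\omega^{2g-2}\,\mathsf O$. For the K3 fibrations of Table 1 it is therefore a meromorphic modular form of weight $4g-4$.*

We do not bound the orders of the poles, and we do not treat K3 fibres outside Table 1.

### 1.2 Motivation

Type II strings on a K3-fibred Calabi–Yau threefold are expected to be dual to heterotic strings, with the area of the base as the dilaton [KV, KLM]. Heterotic T-duality then predicts modularity in $T$ at each base degree. Degree zero is perturbative on the heterotic side. It is governed by Noether–Lefschetz theory and the Katz–Klemm–Vafa formula [MP, PT], see also [OW].

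Positive base degrees are instanton corrections, and much less is known about them. Lian and Yau [LY] expanded the mirror map to third order in the base parameter and met the integral $h$. For the degree 12 threefold in $\mathbb P(1,1,2,2,6)$, Henningson and Moore [HM] found by experiment a substitution that makes the genus zero series modular, and checked it up to base degree 7. Doran, Pioline and Schimannek [DPS] verified modularity in genus zero and low base degree for a list of two-parameter models. They ask for its mathematical origin, and for modular generating functions in higher genus and higher base degree.

Theorems 1 and 3 answer these questions for the fibrations above. Our graph sum is not the particular substitution of [HM]. Related conjectures are due to Lho [Lh] for quasimap invariants, and to Oberdieck and Pixton [OP] for elliptic fibrations.

When $B$ is a point and $X$ is the quintic, statements like Theorems 2 and 3 were predicted in [YY, BCOV], and polynomiality was proved in [CGL, GJR]. From [CGL] we take the idea of placing $X$ in a larger theory with a torus action, whose invariants are polynomial for dimension reasons. Our larger space is a conic bundle that is Fano over $B$. It is a variant of the master space of Fan and Lee [FL]. The localization argument follows Givental and [CGT].

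## 2. Preliminaries

### 2.1 Givental's formalism

Cohomology has complex coefficients, cohomological degrees are halved, and signs for odd classes are suppressed. We put $\deg z=1$ and give Novikov variables degree $0$. The degree of an operator is the amount by which it raises degree.

Our $z$ is the negative of the one in [G2, CG]. Thus an input $\gamma z^k$ means $\gamma(-\psi)^k$, and potentials are functions of $\mathbf q(z)=z+\mathbf t(z)$. *Correlators* are the Taylor coefficients of the logarithm of a potential, taken at $\mathbf q=z$ unless another centre is named. Equalities of potentials hold up to a factor independent of $\mathbf q$.

Let $\eta^{-1}=\sum\phi_a\otimes\phi^a$ be the inverse pairing, and put
$$J_\tau(z)\gamma=\gamma+\sum_a\Big\langle\!\!\Big\langle\gamma,\frac{\phi_a}{z-\psi}\Big\rangle\!\!\Big\rangle_{0,\tau}\phi^a .$$
Write $M^\dagger(z)=M(-z)^*$. An operator $M$ is *symplectic* if $M^\dagger=M^{-1}$, *negative* if $M=1+O(1/z)$, and *positive* if it is a power series in $z$. We use the following facts from [G2, CG, PPZ].

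**(Q1)** The operator $J_\tau$ is symplectic, and $\mathcal D=\widehat J_\tau\mathcal A_\tau$, where $\mathcal A_\tau$ is the ancestor potential. For a divisor class $p$ we have $(p+z\partial_p)J_\tau=J_\tau\circ(p\,*_\tau)$. Here $\partial_p$ multiplies a Novikov monomial by its $p$-degree.

**(Q2)** For negative symplectic $M$ we have $(\widehat M\mathcal D)(\mathbf q)=e^{w(\mathbf q)/\hbar}\mathcal D([M^{-1}\mathbf q]_+)$. The coefficients of the quadratic form $w$ are finite sums of pairings of coefficients of $M^{-1}$.

**(Q3)** For positive symplectic $M$, the correlators of $\widehat M^{-1}\mathcal A$ at a centre $\mathbf c$ are sums over graphs. The vertices carry correlators of $\mathcal A$ at $M\mathbf c$, the legs carry $M(z)$, and the edges carry
$$\frac{(M(z)\otimes M(w))\,\eta^{-1}-\eta^{-1}}{z+w}.$$
Call a series *tame* if its correlators vanish in the unstable range and when they contain more than $3g-3+n$ powers of $z$. Ancestor potentials are tame. On tame series the graph sums are finite and define a group action.

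**(Q4)** (Quantum Riemann–Roch.) Let $N_i$ be line bundles with classes $n_i$, and let $\lambda_i\ne0$. Twist the theory by the inverse of the product of the Chern polynomials of $R\pi_*N_i$, evaluated at $1/\lambda_i$. Then $\mathcal D^{tw}=\widehat\Delta\mathcal D$ with $\Delta=\exp(-\sum\vartheta_i(n_i))$. The series $\vartheta_i(y)$ is a sum of homogeneous polynomials in $y,z^{\pm1}$ of positive degree, and
$$\vartheta_i(y+z)-\vartheta_i(y)=-\log\big(1+(y+z)/\lambda_i\big).$$

To justify composing these operators, define the *weight* of a genus $g$ correlator of $X$ with inputs of degrees $a_i$ as $\sum(a_i-1)+(\dim X-3)(g-1)$. The class $c_1(X)$ is pulled back from $B$. So all nonzero correlators of $\mathcal D_X$ over $\beta$ have the same weight $c_1(X)\cdot\beta$. The twisted and ancestor potentials used below have weight bounded above in each Novikov degree.

The quantization of a quadratic Hamiltonian of degree $k$ lowers weight by $k$. Hence the symplectic operators that are $1+(\text{positive degree})$ modulo Novikov variables act projectively on such potentials. For the same reason, these potentials can be expanded at $z+\mathbf v$ whenever $\mathbf v$ has degree $\ge2$ modulo Novikov variables.

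### 2.2 Rings of definition

Our series will involve Novikov monomials $x^m\ell^kQ^\beta$, where $\ell$ is an auxiliary variable. Let $\mathsf A$ be a ring with $\mathsf O\subset\mathsf A\subset\mathbb C((x))$. A series is *defined over* $\mathsf A$ if its coefficient of each $Q^\beta$ is a Laurent series in $z$ over $\mathsf A[\ell^{\pm1}]$. An operator is *unipotent* if it is $1+(\text{positive degree})$ modulo $Q$.

**Lemma 1.** *A unipotent operator $W$ factors as $W_-W_+$, with $W_-$ negative, $W_+$ positive and both unipotent. If $W$ is defined over $\mathsf A$, so are $W_\pm$. If $W=W'K$ with $W'$ negative and invertible and $K$ positive, then $W'=W_-$.*

*Proof.* We use induction on $\beta$ and, for fixed $\beta$, on the degree. At each step the sum of the new terms of $W_-$ and $W_+$ is a polynomial in known terms, and we separate the powers of $z$. For the last claim, $KW_+^{-1}=(W_-^{-1}W')^{-1}$ is both positive and negative, so it equals $1$. ∎

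The same induction factors any operator that is $1+(\text{positive degree})$ modulo all Novikov variables. By uniqueness, the factors of a symplectic operator are symplectic.

**Lemma 2.** *Let $R=(K,K'):\mathcal H\to\mathcal H_1\oplus\mathcal H_2$ be positive and symplectic. Let $\mathcal A$ be tame, with $\widehat R\mathcal A=\mathcal B_1\otimes\mathcal B_2$. Suppose that $K$, the correlators of $\mathcal A$, and the pairings and inverse pairings of $\mathcal H$ and $\mathcal H_1$ are defined over $\mathsf A$. Then so are the correlators of $\mathcal B_1$ with at least one input.*

*Proof.* The operator $\Pi=K^\dagger K$ is a self-adjoint projector. Put $\Pi_0=\Pi(0)$ and
$$\Xi_0=\Pi_0\Pi+(1-\Pi_0)(1-\Pi)=1+O(z).$$
We have $\Xi_0\Pi=\Pi_0\Xi_0$, so $\Xi_0\Xi_0^\dagger$ commutes with $\Pi_0$. Therefore $\Xi=(\Xi_0\Xi_0^\dagger)^{-1/2}\Xi_0$ is positive, symplectic and defined over $\mathsf A$, and $\Xi\Pi=\Pi_0\Xi$.

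Now $R\Xi^{-1}$ maps $\operatorname{im}\Pi_0$ to $\mathcal H_1$ and $\ker\Pi_0$ to $\mathcal H_2$. So $\widehat\Xi\mathcal A$ is a product of two series on these summands. The correlators of the first factor with at least one input are correlators of $\widehat\Xi\mathcal A$, and are defined over $\mathsf A$ by (Q3). Applying $K\Xi^{-1}$ to this factor gives $\mathcal B_1$. ∎

## 3. A Fano conic bundle

### 3.1 Geometry

Put $d=d_r$, $N_1=\mathcal O(1)$ and $N_2=\mathcal O(d-1)\otimes L_r$, with classes $n_1$ and $n_2$. Define
$$Z=\{w_1w_2f_r=uv\}\subset\mathbb P(\mathcal O\oplus N_1)\times_Y\mathbb P(\mathcal O\oplus N_2),$$
where the fibre coordinates are $[w_1:u]$ and $[w_2:v]$. This is a conic bundle over $Y$ with discriminant $X$. It is also the blow-up of $\mathbb P(\mathcal O\oplus N_1)$ along $\{u=f_r=0\}\cong X$, so it is smooth.

Let $\mathbb C^*$ act on $u$ and $v$ with weights $1$ and $-1$, with equivariant parameter $\lambda$. Let $p_i$ be the class of $\{w_i=0\}$. The fixed locus $F$ has three components:
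$$X=\{u=v=0\},\qquad Y_1=\{w_1=v=0\},\qquad Y_2=\{u=w_2=0\}.$$
Each $Y_i$ is a copy of $Y$. On $X$ we have $p_1=p_2=0$, and the normal bundle has Chern roots $\lambda+n_1$ and $-\lambda+n_2$.

We set $\lambda=\sqrt{-1}$ and identify $H^*_{\mathbb C^*}(Z)$ with $H^*(F)$ by restriction. A curve class $\delta$ over $\beta$, with degrees $(m,k_1,k_2)$ against $(H,p_1,p_2)$, receives the monomial
$$\mathsf n(\delta)=\lambda^{n_1\cdot\delta}(-\lambda)^{n_2\cdot\delta}\,x^m\ell_1^{k_1}\ell_2^{k_2}Q^\beta .$$
We put $\ell_1=\ell_2=\ell$, except when we differentiate in these variables. Since $\lambda\cdot(-\lambda)=1$, the local theory of $X\subset Z$ is exactly the twisted theory of (Q4). Its weights are $(\lambda_1,\lambda_2)=(\lambda,-\lambda)$ and its monomials are $x^mQ^\beta$.

Let $J^Z$ and $\mathcal A^Z$ belong to the equivariant theory of $Z$ at $\tau=0$. Each Novikov coefficient of $J^Z$ is a rational function of $z$, which we expand at $z=0$. A superscript $v$, for vertical, means that we set $Q=0$.

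**Proposition 1.** *For each $\beta$, every correlator of $\mathcal A^Z$ is a Laurent polynomial in $x$ and $\ell$. Moreover $J^Z=J^{Z,v}U$, where $U=1+O(Q)$ is defined over $\mathsf O$.*

*Proof.* Modulo $H^2(B)$ we have $c_1(Z)=p_1+p_2+dH$. This class restricts to $dH$, $(d-1)H$ and $H$ on $X$, $Y_1$ and $Y_2$. It has degree $1$ on each component of a singular conic. Every curve degenerates to a $\mathbb C^*$-invariant one, so $c_1(Z)-H$ is nef over $B$. The class $c_1(Z)+H$ is ample over $B$ already on the ambient bundle. Hence $c_1(Z)$ is ample over $B$.

Equivariant invariants of $Z$ are polynomials in $\lambda$. So they vanish when the virtual dimension exceeds the degree of the inputs. This bounds $c_1(Z)\cdot\delta$, and leaves finitely many classes over $\beta$.

Let $p$ be an ample class on $B$. It commutes with $J^{Z,v}$, and $p\,*$ is the cup product modulo $Q$. By (Q1),
$$\big(z\,(p\cdot\beta)+\operatorname{ad}p\big)U_\beta=\sum_{\beta'\ne0}U_{\beta-\beta'}\,(p\,*)_{\beta'} .$$
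Since $\operatorname{ad}p$ is nilpotent, the second claim follows from the first by induction on $\beta$. ∎

### 3.2 Localization

The next formula is proved in [CGT] for toric bundles. In $Z$ the one-dimensional orbits move in families and break, so we give an argument that does not use their structure. Let $J^F_\tau$ and $\mathcal A^F_\tau$ belong to the local theory of $F$.

**Proposition 2.** *There are a class $\tau\equiv0$ and a positive symplectic operator $R\equiv1$, modulo Novikov variables, such that*
$$\text{(a)}\quad J^Z=J^F_\tau R,\qquad\qquad\text{(b)}\quad \widehat R\,\mathcal A^Z=\mathcal A^F_\tau .$$

*Proof.* Consider a $\mathbb C^*$-fixed stable map. A *vertex* is a maximal connected subcurve mapped into $F$. Every other component is *moving*: it covers an orbit closure, is rational, and has at most two special points.

Assume $2g-2+n>0$. Stabilization to $\overline M_{g,n}$ contracts all moving components. Keep the vertices that are not contracted to points, and cut the curve at the nodes where they meet moving components. What remains consists of genus zero pieces of three kinds:

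- *tails*, with one cut point;
- *legs*, with one cut point and one marking;
- *edges*, with two cut points.

Smoothing a cut node has nonzero weight. By virtual localization [GP] and the splitting axiom, the contribution of a fixed locus therefore factors over vertices and pieces. Each cut contributes $1/(-\psi-\psi')$.

Let $\langle\ \rangle^\circ$ be the contribution of those genus zero fixed loci on which every marking that carries $\psi$ lies on a moving component. Summing over tails, legs and edges gives
$$\mathbf t(z)=\sum\Big\langle\frac{\phi_a}{z-\psi}\Big\rangle^{\!\circ}\phi^a,\qquad
\mathbf b(z)\gamma=\gamma+\sum\Big\langle\gamma,\frac{\phi_a}{z-\psi}\Big\rangle^{\!\circ}\phi^a,$$
$$\mathbf e(z,w)=\sum\Big\langle\frac{\phi_a}{z-\psi},\frac{\phi_b}{w-\psi}\Big\rangle^{\!\circ}\phi^a\otimes\phi^b .$$
These are power series in $z$ and $w$, because $\psi$ is invertible there. Thus $\mathcal A^Z$ is a sum over stable graphs. Each vertex carries a descendant correlator of $F$, with $\mathbf b$ on the legs, $\mathbf e$ on the edges, and any number of inputs $\mathbf t$.

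Write $J=J^F_\tau$. Choose $\tau$, by induction on the Novikov degree, so that $\mathbf s=[J^{-1}(z+\mathbf t)]_+-z$ vanishes at $z=0$. We use the comparison of descendants and ancestors [KM], [CG, Appendix 2]. It turns the vertex correlators into ancestor correlators at $\tau$, replacing $\mathbf t$ by $\mathbf s$ and every other input $\mathbf a$ by $[J^{-1}\mathbf a]_+$. Since $\mathbf s(0)=0$, the ancestor classes at the original markings may be taken before or after forgetting the tails.

In genus zero, the same comparison says that the point of Givental's cone over $z+\mathbf t$ is $J(z+\mathbf s)$. It also says that the two-point correlators at $\mathbf t$ equal those at $\tau$. In particular,
$$\mathbf a+\sum\Big\langle\!\!\Big\langle\mathbf a,\frac{\phi_a}{z-\psi}\Big\rangle\!\!\Big\rangle_{0,\mathbf t}\phi^a=J\,[J^{-1}\mathbf a]_+ .\tag{2}$$

Define $R\gamma=[J^{-1}\mathbf b\gamma]_+$. We now localize three genus zero series of $Z$. In each, a marking that carries $\psi$ lies either on a moving component or on a vertex.

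- For $J^Z\gamma$, formula (2) gives $J^Z=JR$. This is (a), and it shows that $R$ is symplectic.
- For the one-point series we get $zJ^Z1=J(z+\mathbf s)$. Hence $z+\mathbf s=zR1$.
- The series with two descendant markings, including its unstable term, is $(J^Z(z)\otimes J^Z(w))\eta^{-1}/(z+w)$. The unstable term and the loci with both markings on one vertex contribute $(J(z)\otimes J(w))\eta^{-1}/(z+w)$. By (2), the other loci contribute $(J\otimes J)[(J^{-1}\otimes J^{-1})\mathbf e]_{++}$. Hence
$$[(J^{-1}\otimes J^{-1})\mathbf e]_{++}=\frac{(R(z)\otimes R(w))\eta^{-1}-\eta^{-1}}{z+w}.$$

The legs, the centre and the edges are therefore those of $\widehat R^{-1}\mathcal A^F_\tau$ in (Q3). ∎

The proof of (a) uses only push-forwards along evaluation maps. So it applies equally to varieties that are projective over an affine space, equivariantly for any further group commuting with $\mathbb C^*$.

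Let $R_X$ be the component of $R$ with values in $H^*(X)$. From now on $\tau$ denotes the $X$-component of the class in Proposition 2, plus $2\ell\cdot1$. This shift does not change the ancestor potential. Define
$$\Phi=e^{(\ell_1+\ell_2)/z}\,\Delta^{-1}\,(J^Z)|_X=\Delta^{-1}J^{tw}_\tau R_X .\tag{3}$$
It maps $H^*(F)$ to $H^*(X)$ and satisfies $\Phi\Phi^\dagger=1$. By Proposition 1, $\Phi=\Phi^vU$.

## 4. The limit $Q=0$

### 4.1 The universal family

In general $H^*(X)$ contains many classes that do not come from $P$. We control them through the universal family, which has no such classes.

Let $\mathbb A$ be the vector space of tuples of forms of degrees $d_i$ in $N$ variables, with the action of $G=\mathrm{GL}_N\times(\mathbb C^*)^r$. Let $\mathcal X,\mathcal Y,\mathcal Z$ be the universal families over $\mathbb A$. Put $\mathsf k=H^*_G(\mathrm{pt})$ and $\mathsf k_P=\mathsf k[H]/(c(H))$. Both $\mathcal X$ and $\mathcal Y$ are vector bundles over $\mathbb P^{N-1}$, so their equivariant cohomology is $\mathsf k_P$. We complete with respect to cohomological degree, and read all conditions on series one cohomological degree at a time.

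Let $\mathcal F$ be $\mathcal X$ or $\mathcal Y$. Push-forward from $\mathcal F$ to $\mathbb A\times\mathbb P^{N-1}$ is multiplication by a class $e_{\mathcal F}$, equal to $e(H)$ or to $e(H)/e_r(H)$. Call an operator $H^*_G(\mathcal F)\to H^*_G(\mathcal X)$ *standard* if it has the form
$$\gamma\mapsto b\gamma+A(e_{\mathcal F}\gamma),\qquad b\in\mathsf k_P,\quad A\in\operatorname{End}_{\mathsf k}\mathsf k_P .$$
Its *specialization* is the operator $\alpha\mapsto b\,\alpha|_X+A(\iota_*\alpha)|_X$, from $H^*(X)$ or $H^*(Y)$ to $H^*(X)$.

**Lemma 3.** *Specialization is well defined and respects composition. The coefficients of the universal operators $J^v_0$ of $\mathcal X$ and $\Phi^v$ of $\mathcal Z$ are standard, block by block. They specialize to those of $X$ and $Z$.*

*Proof.* Suppose that $b+A\circ e_{\mathcal F}=0$. The class $e_{\mathcal F}$ is invertible over the fraction field of $\mathsf k$, so $A$ is multiplication by $A(1)$. The specialization is then $(b+A(1)e_{\mathcal F})\,\alpha|_X=0$. Compatibility with composition follows from the projection and self-intersection formulas.

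The coefficients at $z=\infty$ of $J_0^v$ and of the blocks of $J^{Z,v}|_X$ are given by correspondences. These are the classes $\mathrm{ev}_*(\psi^k[\overline M_{0,2}]^{vir})$, restricted to $\mathcal X\times_{\mathbb A}\mathcal F$. This space maps to $\mathbb P^{N-1}\times\mathbb P^{N-1}$. Over the diagonal it equals $\mathcal X$, and over the complement it is a vector bundle. By excision, each equivariant Chow class on it is the sum of a class on the diagonal and a class pulled back from $\mathbb P^{N-1}\times\mathbb P^{N-1}$. These give the two terms of a standard operator.

Now twist $\mathcal Z\to\mathbb A$ by the $G$-bundle $(V,L_i)$ on $B$. The variety $Z$ is cut out of the result by a section of a bundle pulled back from $B$. That bundle is trivial on vertical curves. By [KKP], the correspondences for $Z$ are therefore the Gysin pull-backs of the universal ones, and the same holds for $X$. This pull-back is specialization.

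Finally, the standard operators of a given degree form a linear subspace. So we may re-expand the rational functions of $z$ at $z=0$. The factors $\Delta^{-1}$ and the inverse Euler classes of the fixed components are multiplication operators, and preserve standardness. ∎

Specialization is $\mathbb C$-linear, so it preserves the property of being defined over $\mathsf O$.

### 4.2 Hypergeometric functions

Put $D=H+z\theta$ and $\sigma=(t-\log x)H+h$, so that $I=\omega(1+\sigma/z+\cdots)$. Let $C$ be vertical quantum multiplication by $H+\theta\sigma$ at the point $\sigma$. By (Q1),
$$D\circ J^v_\sigma=J^v_\sigma\circ(z\theta+C).\tag{4}$$

**Proposition 3.** *(a) In the universal family, the span of all $D^kI$ over $\mathsf k\otimes\mathsf O[z]$ equals $\mathbb I(\mathsf k_P\otimes\mathsf O[z])$.*

*(b) On $H^*(X)$ we have $\mathbb I=J^v_\sigma\mathsf R$. The operator $\mathsf R$ is $H^*(B)$-linear of degree $0$, and $\mathsf R1=\omega$. The operator $\mathbb I^{-1}(D\mathbb I)$ is defined over $\mathsf O$.*

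*Proof.* Let $\mu(y)=\prod_i\prod_{j=1}^{d_i-1}(e_i(y)+jz)$. The recursion for $I_m$ gives the Picard–Fuchs equation
$$c(D)I=e(D)\,x\,\mu(D)I .$$
It has order $N$ and leading coefficient $1-ax$.

For $k<N-r$, formula (1) gives $\mathbb I H^k=D^kI$. For $0\le k<r$, divide $y^kc(y)=e(y)\kappa_k(y)+\rho_k(y)$ with $\deg_y\rho_k<r$. By the Picard–Fuchs equation, $e(D)$ maps
$$\big(\kappa_k(D)-D^kx\,\mu(D)\big)I$$
to $-\rho_k(D)I$. Comparing coefficients of $x^m$ with (1), we see that this series is $\mathbb I\kappa_k(H)$.

The classes $H^k$ and $\kappa_k(H)$ form a basis of $\mathsf k_P$. The corresponding differential operators have orders $0,\dots,N-1$, and their leading coefficients are units of $\mathsf O$. This proves (a).

Givental's mirror theorem [G1] states that $I=\omega J^v_\sigma1$ in the universal family. By (a) and (4), the operator $(J^v_\sigma)^{-1}\mathbb I$ is positive. It has degree $0$, so it is polynomial in $z$. The last claim of (b) follows from (a). The operator $\mathbb I$ is standard by (1), and $J^v_\sigma$ is standard by Lemma 3 and the divisor equation. So all of this specializes to $X$. ∎

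### 4.3 The conic bundle in the limit

**Proposition 4.** *Write $\Phi^v=\mathbb I\,\Psi$.*

*(a) The operator $\Psi$ is defined over $\mathsf O$, and $\Psi1=1+(\text{positive degree})$.*

*(b) The operators $\mathsf G$ and $\mathsf G^{-1}$ are defined over $\mathsf O$.*

*(c) There is a positive operator $\jmath:H^*(X)\to H^*(F)$, defined over $\mathsf O$, such that $\Psi\jmath$ is unipotent.*

*Proof.* We begin in the universal family. Write $(y)_k=\prod_{j\le k}(y+jz)/\prod_{j\le0}(y+jz)$. The variety $\mathcal Z$ is cut out by nef line bundles in the product of $\mathbb A$ and a toric variety. The mirror theorem [G1], together with [KKP], gives
$$e^{(\ell_1+\ell_2)/z}J^{Z,v}1=\sum_{\delta=(m,k_1,k_2)}\frac{\mathsf n(\delta)\,I_m}{(n_1+n_2)_{dm}}\cdot\frac{(p_1+p_2+n_1+n_2)_{dm+k_1+k_2}}{(p_1)_{k_1}(p_2)_{k_2}(p_1+n_1+\lambda)_{m+k_1}(p_2+n_2-\lambda)_{(d-1)m+k_2}} .\tag{5}$$
The sum is over $m\ge0$, $k_1\ge-m$ and $k_2\ge-(d-1)m$. A term is $O(z^{-dm-k_1-k_2-\epsilon})$, where $\epsilon$ is the number of negative $k_i$. So the right side is $1+(\ell_1+\ell_2)/z+O(z^{-2})$, and no further mirror transformation occurs.

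On $\mathcal X$ only the terms with $k_1,k_2\ge0$ survive. By (Q4),
$$(n_i+\lambda_i)_k^{-1}=\lambda_i^{-k}\exp\big(\vartheta_i(n_i+kz)-\vartheta_i(n_i)\big).$$
Let $D_i$ be $n_i$ with $H$ replaced by $D$. Then (5) becomes
$$\Phi^v1=\sum_{k_1,k_2\ge0}\frac{(\ell_1/\lambda)^{k_1}(-\ell_2/\lambda)^{k_2}}{k_1!\,k_2!}\prod_{j=1}^{k_1+k_2}\Big(\frac{D_1+D_2}{z}+j\Big)\,e^{\vartheta_1(D_1+k_1z)+\vartheta_2(D_2+k_2z)}\,I .\tag{6}$$

Each homogeneous part of the exponential is a polynomial in $k_1$ and $k_2$. For a polynomial $\varrho$ of degree less than $k$,
$$\sum_{k_1+k_2=k}\frac{(-1)^{k_2}\varrho(k_1,k_2)}{k_1!\,k_2!}=0 .$$
So at $\ell_1=\ell_2$, each homogeneous part of (6) is a polynomial in $D,z^{\pm1},\ell$ over $\mathsf k$, applied to $I$. The part of degree $0$ is $I$. The same finiteness holds if we first apply any number of derivatives $\ell_i\partial_{\ell_i}$.

By the blow-up description, $H$, $p_1$ and $p_2$ generate the equivariant cohomology of $\mathcal Z$ over $\mathsf k[\lambda]$. Quantum corrections lower cohomological degree, because $c_1(\mathcal Z)$ is positive on curves. By induction on the degree, every class is obtained from $1$ by applying a polynomial in the operators
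$$\nabla=z\theta+H*,\qquad z\ell_i\partial_{\ell_i}+(p_i*)+\ell_i\quad(i=1,2).$$
Its coefficients are polynomial in $z$ and in Novikov monomials. By (Q1), $\Phi^v$ carries these operators to $D$ and $z\ell_i\partial_{\ell_i}$. Proposition 3(a) now shows that the universal $\Psi$ satisfies (a). By Lemma 3, so does its specialization.

Still in the universal family, let $\Psi_-$ be the negative factor of $\mathbb I^{-1}\Delta^{-1}J^{tw}_\tau$. By (3), $\Psi=\Psi_-\Psi_+$ with $\Psi_+$ positive. Thus $\Psi_-$ is also the negative factor of the $\mathcal X$-block of $\Psi$. The induction of §2.2 stays within the ring of standard operators, so $\Psi_-$ and $\Psi_+$ are standard.

For a homogeneous basis element $\phi$ of $\mathsf k_P$, write $\mathbb I\phi=P_\phi(D)I$ as in the proof of Proposition 3. Put $\jmath_0\phi=P_\phi(\nabla)1$. By (6), $\Psi\jmath_0$ is unipotent and defined over $\mathsf O$. Lemma 1 shows that $\Psi_-$ has both properties. Hence $\Psi_+$ is defined over $\mathsf O$ as well. We now specialize $\Psi_\pm$ to $X$.

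From $\Phi^v\Phi^{v\dagger}=1$ we get $\mathsf G^{-1}=\Psi\Psi^\dagger$, which is defined over $\mathsf O$. By homogeneity, its determinant is $\mathsf d=(\det\mathsf R_0)^{-2}$, so $\mathsf d\in\mathsf O$. By (4), the trace of $\mathbb I^{-1}(D\mathbb I)$ is $\operatorname{tr}C+z\theta\log\det\mathsf R_0$. So $\theta\mathsf d/\mathsf d\in\mathsf O$, and $\mathsf d$ has no zeros outside $x=0,1/a$. It is therefore a unit, and Cramer's rule gives (b).

Finally,
$$\Psi_+\Psi_+^\dagger=\Psi_-^{-1}\mathsf G^{-1}(\Psi_-^\dagger)^{-1}$$
is positive, and equals $\mathsf G^{-1}$ up to terms of positive degree. So its inverse is positive and defined over $\mathsf O$. Take $\jmath=\Psi_+^\dagger(\Psi_+\Psi_+^\dagger)^{-1}$. Then $\Psi\jmath=\Psi_-$. ∎

## 5. Proof of Theorems 2 and 3

Both theorems are cases of one statement.

**Proposition 5.** *Let $S=1+O(z)$ be a symplectic operator of degree $0$ over $\mathbb C[[x]]$, congruent to $1$ modulo $x$. Put $M=J^v_\sigma S$, and suppose that $\mathsf R'=\mathsf R_0^{-1}M^{-1}\mathbb I$ is defined over $\mathsf A$. Then in genus $g$ and base class $\beta$, every correlator of $\mathcal D_M=\widehat M^{-1}\mathcal D_X$ with $n\ge1$ inputs $\bar\gamma_iz^{k_i}$ lies in $\omega^{2g-2}\mathsf A$.*

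*Proof.* Factor $M^{-1}\Delta^{-1}J^{tw}_\tau=W_-W_+$. By (Q1) and (Q4),
$$\mathcal D_M=\widehat W_-\,\mathcal B,\qquad \mathcal B=\widehat W_+\,\mathcal A^{tw}_\tau .$$

*Step 1: the operators.* Put $W'=\mathsf R_0^{-1}W_-\mathsf R_0$ and $K=\mathsf R_0^{-1}W_+R_X$. By (3) and Propositions 1 and 4,
$$W'K=\mathsf R_0^{-1}M^{-1}\Phi=\mathsf R'\,\Psi\,U,$$
and the right side is defined over $\mathsf A$. The operator $\mathsf R'=1+O(z)$ has degree $0$. So it fixes $1$, and its inverse is defined over $\mathsf A$. By Proposition 4(c), $\mathsf R'\Psi U\jmath\,\mathsf R'^{-1}$ is unipotent. Lemma 1 shows that $W'$ is unipotent and defined over $\mathsf A$. Hence $K$ is defined over $\mathsf A$.

*Step 2: the correlators at a shifted centre.* We use the frame $\mathsf R_0\gamma$ of $H^*(X)$. In this frame the pairing is $\mathsf G(0)$, which is invertible over $\mathsf O$ by Proposition 4(b).

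By Proposition 2(b), the operator $R$ followed by $W_+$ on the $X$-component takes $\mathcal A^Z$ to the product of $\mathcal B$ and a potential on $H^*(Y_1\sqcup Y_2)$. We apply Lemma 2, using Proposition 1 and Step 1. It shows that the correlators of $\mathcal B$ at the centre $\mathbf c=zW_+R_X1$, with inputs $\mathsf R_0\gamma_iz^{k_i}$, are defined over $\mathsf A$.

By (Q2), the same is true of the correlators of $\mathcal D_M$ at
$$\mathbf c'=[W_-\mathbf c]_+=\mathsf R_0\,[z\,\mathsf R'\Psi U1]_+=\omega z+\mathsf R_0\mathbf v .$$
Here $\mathbf v$ is defined over $\mathsf A$. By Proposition 4(a), it has degree $\ge2$ modulo $Q$.

*Step 3: moving the centre.* Since $M$ has degree $0$, the correlators of $\mathcal D_M$ at $\omega z$ in class $\beta$ have weight $c_1(X)\cdot\beta$. A term of $\mathbf v$ without $Q$ adds at least $1$ to the weight. A term with $Q$ adds at least $-1$, and only boundedly many such terms occur for a given $\beta$. So the correlators at $\mathbf c'$ have weight bounded above in each class $\beta$.

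Taylor's formula expresses a correlator at $\omega z$ through the correlators at $\mathbf c'$ with extra inputs $-\mathsf R_0\mathbf v$. By the weight bound, this sum is finite for each $\beta$. Hence the correlators at $\omega z$ with inputs $\mathsf R_0\gamma_iz^{k_i}$ lie in $\mathsf A[\ell^{\pm1}]$. They do not depend on $\ell$, so they lie in $\mathsf A$.

By the dilaton equation, they are $\omega^{2-2g-n}$ times the correlators at $z$. Since $\mathsf R_0\gamma=\omega\bar\gamma$, the proposition follows. ∎

For Theorem 2, take $S=1$ and $\mathsf A=\mathsf M$. By (Q2), the primary correlators of $\mathcal D_M$ in our range are those of $X$ at the point $\sigma$. By the divisor equation these are the series $e^{h\cdot\beta}F_{g,\beta}$. The case $n=0$ follows from the divisor equation for an ample class on $B$ if $\beta\ne0$, and from the dilaton equation if $\beta=0$.

For Theorem 3, put $\mathsf N=(\mathsf G(0)^{-1}\mathsf G)^{-1/2}$. This operator is self-adjoint for the pairing $\mathsf G(0)$, so $\mathsf N^\dagger\mathsf G\mathsf N=\mathsf G(0)$. Thus $S=\mathsf R\mathsf N\mathsf R_0^{-1}$ is symplectic, and $M=\mathbb J$. The operator $\mathsf R'=\mathsf N^{-1}$ is defined over $\mathsf O$ by Proposition 4(b), so we may take $\mathsf A=\mathsf O$. The last sentence of Theorem 3 follows from (7) below. ∎

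## 6. Proof of Theorem 1

### 6.1 Modular forms and the hypergeometric equation

We use the following classical facts, see [LY]. For the fibres in Table 1, $x$ is the listed Hauptmodul as a function of $T$. It takes the values $0,1/a,\infty$ only at cusps and elliptic points, and is unramified elsewhere. The function $\varphi=d\log x/dt=1/\theta t$ is a meromorphic modular form of weight $2$, and
$$\omega^2=\varphi^2/(1-ax).\tag{7}$$

By Clausen's formula, $\omega={}_2F_1(\alpha,\tfrac12-\alpha;1;ax)^2$, with $\alpha=\frac1{12},\frac18,\frac16,\frac14$ for $\nu=1,2,3,4$. The third order hypergeometric operator $\mathcal L$ of $\omega$ has leading term $(1-ax)\theta^3$ and solutions $\omega,\omega t,\omega t^2$.

Put $\xi=\theta\omega/\omega$. By (7), $\xi\in\mathsf Q_0$. Gauss's equation and (7) give
$$\theta\xi=-\frac{\xi^2}2+\frac{ax}{1-ax}\Big(\frac\xi2+\alpha(1-2\alpha)\Big),\qquad \frac{\theta^2t}{\theta t}=-\xi+\frac{ax}{2(1-ax)} .\tag{8}$$

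### 6.2 Generators of $\mathsf M$

Dividing $\iota_*\gamma$ by $e(H)$, we can write any class on $X$ as
$$\gamma=b_0+b_1H+b_2H^2+\gamma',$$
where $b_k\in H^*(B)$ and $\iota_*\gamma'$ has degree less than $r$ in $H$. By (1), $\mathbb I\gamma'=\gamma'+O(1/z)$. Hence $\mathsf R\gamma'=\gamma'$.

For $k\le2$, formula (4) gives $\mathsf RH^k=(z\theta+C)^k\omega$, so $\mathsf R_0H^k=\omega\,C^k1$. We have $C1=(\theta t)H+\theta h$, and therefore
$$\theta(C1)=\frac{\theta^2t}{\theta t}\,C1+\zeta,\qquad \zeta=h''/\varphi^2 .$$
It follows that
$$\mathsf R_0^{-1}\mathsf R\,H=H+z\xi,\qquad
\mathsf R_0^{-1}\mathsf R\,H^2=H^2+z\Big(\Big(2\xi+\frac{\theta^2t}{\theta t}\Big)H+\zeta\Big)+z^2(\theta\xi+\xi^2).$$
By (8), $\mathsf M$ is contained in the $\mathsf O$-algebra generated by $\xi$ and the components of $\zeta$. Since $\omega^{2g-2}$ has weight $4g-4$, Theorem 2 gives the assertion about $F_{g,\beta}$.

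It remains to treat $h'''$. Put $H=0$ and $z=1$ in $I$, and work to first order in the classes of $B$. The result is $\omega+\omega h$. To this order the recursion for $I_m$ has polynomial coefficients, because
$$\frac{c(m)}{e(m)}=\frac{m^2\big(m+c_1(V)-\sum L_i/d_i\big)}{\prod d_i}.$$
So $\omega+\omega h$ is annihilated by a first order deformation of $\mathcal L$ with polynomial coefficients. By (8), the components of $\mathcal L(\omega h)$ lie in $\omega\,\mathsf O[\xi]$.

On the other hand, the solutions and the leading term of $\mathcal L$ give
$$\mathcal L(\omega h)=(1-ax)\,\omega\,\varphi^{-3}h''' .$$
Hence the components of $h'''$ lie in $\varphi^3\mathsf O[\xi]\subset\mathsf Q_6$. ∎

## 7. Main examples

Take $V=\mathcal O^{N-1}\oplus K_B$ and trivial $L_i$, with $-K_B$ globally generated. A general $X$ is then a smooth Calabi–Yau manifold. For $B=\mathbb P^1$, $\mathbb P^2$ and $\mathbb F_0,\mathbb F_1,\mathbb F_2$, we obtain K3-fibred threefolds and fourfolds of the kind tabulated in [HMY, Appendix C]. The K3-fibred complete intersections in $\mathbb P^n\times\mathbb P^1$ listed in [DPS] are also covered, since their linear equations cut out a projective subbundle.

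For $B=\mathbb P^1$ and $V$ as above, $h=2\omega^{-1}\sum\omega_m\chi_mx^m$ times the class of a point. With quartic fibres, $X$ is the resolved octic in $\mathbb P(1,1,2,2,2)$. The numbers of [CDFKM] give $F_{0,1}=4+640q+72224q^2+7539200q^3+\cdots$, and so
$$e^h\omega^2F_{0,1}=4\,(1+256x+256^2x^2+256^3x^3+\cdots).$$

With sextic double planes, $X$ is the resolved degree 12 threefold in $\mathbb P(1,1,2,2,6)$. Here $F_{0,1}=2+2496q+1941264q^2+\cdots$ by [HM], and so
$$e^h\omega^2F_{0,1}=2\,(1+1728x+1728^2x^2+\cdots).$$
In both cases these are the first terms of a multiple of $(1-ax)^{-1}\in\mathsf O$.

## Appendix A. Sextic double planes

Let $V$ have rank $3$, and let $f\in H^0(P,\mathcal O(6))$ have a smooth divisor. Let $X=\{y^2=f\}$. Put $a=1728$ and
$$I_m=\frac{(6H)_{6m}}{(3H)_{3m}\prod_{j=1}^mc(H+jz)} .$$
Define $\omega$, $t$ and $h$ by $I=\omega(1+\sigma/z+\cdots)$, as in §4.2. The Picard–Fuchs equation is
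$$c(D)I=8x(6D+z)(6D+3z)(6D+5z)I .$$
The covering involution splits $H^*(X)=H^*(P)\oplus\mathcal H^-$. Define $\mathbb I(bH^k)=bD^kI$ for $b\in H^*(B)$ and $k\le2$, and $\mathbb I=1$ on $\mathcal H^-$. We prove Propositions 3(b) and 4 in this setting. Sections 5 and 6 then apply, with $\mathcal H^-$ in the role of the classes $\gamma'$.

**The conic bundle.** Let $Y=\{y^2=f+s^3\}$ in the $\mathbb P(1,1,1,2,3)$-bundle in which $s$ and $y$ have weights $2$ and $3$. It is smooth and avoids the orbifold locus. We have $X=\{s=0\}$, and $c_1(Y)=2H$ modulo $H^2(B)$. Put $Z=\{w_1w_2s=uv\}$, with $d=2$ and $n_1=n_2=H$. Section 3 holds without change.

The group $\mu_3$ acts on $Z$ by scaling $s$ and $u$, and it fixes $X$ pointwise. So $\Phi$ factors through the $\mu_3$-invariant classes. The quotient $Y/\mu_3$ is a $\mathbb P(1,1,1,3)$-bundle. By the blow-up formula, the invariant cohomology of $Z$ is the sum of two parts. The first is generated by divisors over $H^*(B)[\lambda]$. The second is the anti-invariant part $E\cdot\mathcal H^-[\lambda]$, where $E$ is the exceptional divisor.

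**The first part.** The vertical $J$-function of $Y$ is $\sum x^mI_m/(2H)_{2m}$, by the mirror theorem for toric stacks [CCIT] and orbifold quantum Lefschetz [Ts]. Brown's theorem for toric bundles [Br] and quantum Lefschetz [CG] then give (5), and also $I=\omega J^v_\sigma1$. The proofs in §4.2 and §4.3 now apply directly, with $H^*(B)$ in place of $\mathsf k$. No specialization is needed.

**The second part.** The class $3H$ is that of the ramification divisor, so $H\cdot\mathcal H^-=0$. Restriction to $X$ identifies the second part with $\lambda\mathcal H^-[\lambda]$.

Consider the universal family over the space $\mathbb A$ of sextics. The part of $\mathcal X\times_{\mathbb A}\mathcal X$ over the diagonal of $\mathbb P^2\times\mathbb P^2$ has dimension $\dim\mathcal X$. The rest is an iterated affine bundle over the complement of the diagonal. Hence a correspondence that lowers cohomological degree is pulled back from $\mathbb P^2\times\mathbb P^2$, and its specialization kills $\mathcal H^-$.

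The contribution of a vertical class $\delta$ to quantum multiplication by a divisor is polynomial in $\lambda$, and homogeneous of degree $1-c_1(Z)\cdot\delta$. So it vanishes on the second part when $c_1(Z)\cdot\delta\ge2$.

If $c_1(Z)\cdot\delta=1$, the fixed curves either lie in some $Y_i$ or are components of singular conics. The former miss $X$ and contribute $0$. The latter are the fibres of the exceptional divisor of a blow-up along $X$, and each of the two families acts by $-1$.

By (Q1), $J^{Z,v}=e^{-(\ell_1+\ell_2)/z}$ on the second part. So $\Phi^v=\Delta^{-1}$ on $\mathcal H^-$, and Proposition 4(a),(c) hold there.

It remains to show that $J^v_\sigma=1$ on $\mathcal H^-$, which gives $\mathsf R=\mathsf G=1$ there. By (3) and the genus zero case of (Q4), $\Phi^v$ is $J^v_{\tau'}$ times a positive operator, for some invariant class $\tau'$. On $H^*(P)$ the operator $(J^v_\sigma)^{-1}J^v_{\tau'}$ is unipotent, by Lemma 1 and Proposition 4(c). So $\tau'-\sigma$ has degree $\ge2$, and $J^v_\sigma$ is the degree $0$ part of $J^v_{\tau'}$. On $\mathcal H^-$ the operator $J^v_{\tau'}$ is the negative factor of $\Delta^{-1}$, whose degree $0$ part is $1$. ∎
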